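\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\numberwithin{equation}{subsection}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{definition}{Definition}[subsection]
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}{Theorem}[subsection]

\begin{document}

\begin{center}
{\large\textbf{ON THE SIMILARITY OF NON-SELFADJOINT\\ ELLIPTIC DIFFERENTIAL OPERATORS}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
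\bigskip

\noindent
\textbf{Abstract}. We show that the principal symbol of a non-selfadjoint elliptic operator can in general be recovered from its similarity class. We first prove that the joint range of all the iterated Poisson brackets of the real and imaginary parts of the symbol is invariant under similarity, and even under conjugation by an arbitrary isomorphism of the spaces of smooth functions. It follows that similar operators with analytic symbols satisfying H\"ormander's bracket condition have symplectically equivalent symbols, up to a finite covering, and that a generic elliptic operator on a closed manifold determines the manifold and its leading coefficients. An elliptic quadratic operator whose variables do not separate, or whose eigenvalues are simple, is similar to no quadratic operator other than its metaplectic conjugates. In general its similarity class contains finitely many metaplectic classes, and we give an example with more than one.

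\section{Introduction}

\subsection{Some facts about spectral instability and similarity}

Two closed operators $P$ and $\tilde P$ on Hilbert spaces are \emph{similar} if $\tilde P=SPS^{-1}$ for a bounded operator $S$ with bounded inverse. Their $\eps$-pseudospectra then satisfy
$$\sigma_{\eps/K}(P)\subset\sigma_\eps(\tilde P)\subset\sigma_{K\eps}(P),\qquad K=\|S\|\,\|S^{-1}\|.$$
Similarity is thus the natural equivalence relation in the study of spectral instability. It retains everything that does not depend on the choice of an equivalent scalar product.

A selfadjoint elliptic operator is determined up to similarity by its eigenvalues. A non-normal one carries more information, and part of it is known to be microlocal. E.B.~Davies \cite{Da}, M.~Zworski \cite{Zw1}, and N.~Dencker, J.~Sj\"ostrand and M.~Zworski \cite{DSZ} related the growth of the resolvent to the Poisson brackets of the real and imaginary parts of the principal symbol. For an elliptic quadratic operator $q^w$ whose symbol has range $\Sigma(q)\neq\cc$, K.~Pravda-Starov \cite{PS} proved that the spectrum is stable exactly when $\{\re q,\im q\}$ vanishes identically. Otherwise the resolvent grows faster than any polynomial along every ray interior to $\Sigma(q)$, and its size near a boundary ray of finite order is controlled by the number of iterated brackets vanishing over that ray. Exponential bounds for the resolvent and the spectral projections were obtained afterwards by M.~Hitrik, J.~Sj\"ostrand and J.~Viola \cite{HSV,Vi}.

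Such results are used to prove that a given operator is not similar to a normal one (see D.~Krej\v{c}i\v{r}\'{\i}k, P.~Siegl, M.~Tater and J.~Viola \cite{KSTV}). The continuity of $S$ is essential there. E.~Caliceti, S.~Graffi, M.~Hitrik and J.~Sj\"ostrand \cite{CGHS}, and recently S.~Malkov \cite{Ma}, studied a weak similarity, in which $S$ is a linear bijection between subspaces containing the generalized eigenfunctions. In this weak sense an elliptic quadratic operator only depends on the Jordan form of its Hamilton map.

\subsection{The rigidity problem for elliptic operators}

The results of \cite{PS} show that a few features of the symbol, which cannot be read off the spectrum, are intrinsic to the operator. One would like to know all the features with this property. We ask the following questions:
\begin{itemize}
\item[-] Are the values of the iterated Poisson brackets similarity invariants?
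\item[-] Does the similarity class determine the principal symbol up to a \emph{real} symplectic transformation? Does it determine the underlying manifold?
\item[-] When are two elliptic quadratic operators similar?
\end{itemize}
We answer the first question positively for every scalar elliptic differential operator, and deduce rigidity theorems for the other two.

The rigidity theorems for intertwining operators that we know of assume that $S$ preserves some additional structure. J.J.~Duistermaat and I.M.~Singer \cite{DS} treat isomorphisms of the whole filtered algebra of pseudodifferential operators (see H.~Christianson \cite{Ch} for the semiclassical case). W.~Arendt, M.~Biegert and A.F.M.~ter Elst \cite{ABE} treat order isomorphisms intertwining two heat semigroups. For Laplacians some assumption is needed, since isospectral manifolds need not even be locally isometric (C.~Gordon \cite{Go}). Here $S$ intertwines a single pair of operators and is otherwise arbitrary.

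\subsection{Semiclassical traces}

A unitary $S$ also intertwines the adjoints, hence all the iterated commutators of $P$ and $P^*$. A general $S$ does not, and it has no reason to be a Fourier integral operator. We get around this by considering the traces
$$\tr\big(S^{-1}\Op(b)\,S\,\Op(a)\big)$$
as a distribution on the product of the two phase spaces. This distribution is neither positive nor bounded as $h\to0$. However, to leading order it is annihilated by one complex function and by one complex vector field. The functions having a power which annihilates it to leading order form an ideal. We show that this ideal is stable under the vector field and under \emph{complex conjugation}. The second property takes the place of the missing relation between the adjoints.

\section{Statement of the results}

\subsection{Notation and preliminary facts}

We work in one of the following two settings.
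\begin{itemize}
\item[-] \emph{Compact setting.} $M$ is a closed connected manifold of dimension $n\geq2$ with a smooth positive density, and $P$ is a scalar differential operator of order $m\geq1$ with smooth complex coefficients and principal symbol $p$. We set $X=T^*M$, $\mathcal E=C^\infty(M)$, $\delta_t(x,\xi)=(x,t\xi)$, and $H^s$ is the usual Sobolev space.
\item[-] \emph{Euclidean setting.} $M=\rr^n$ with $n\geq1$, and $P=p^w$ is the Weyl quantization of a homogeneous polynomial $p(x,\xi)$ of degree $2m\geq2$. We set $X=\rr^{2n}$, $\mathcal E=\mathcal S(\rr^n)$, $\delta_t(x,\xi)=\sqrt t\,(x,\xi)$, and $H^s$ is the domain of $(1+x^2+D_x^2)^s$.
\end{itemize}
Let $X_0$ be $X$ minus the zero section, respectively minus the origin. We always assume that $P$ is \emph{elliptic}, that is, $p\neq0$ on $X_0$. The map $p:X\to\cc$ is then proper, and $P$ is closed on $L^2$ with domain $H^m$. We write $\sigma$ for the symplectic form and $\Vol$ for the Liouville measure. A map commuting with the dilations $\delta_t$ is called homogeneous.

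Throughout, $\tilde P$ is a second elliptic operator in the same setting and with the same $m$. The objects attached to it carry a tilde. No relation between $M$ and $\tilde M$ is assumed.

\begin{definition}
The operators $P$ and $\tilde P$ are \emph{conjugate} if there is an isomorphism of Fr\'echet spaces $S:\mathcal E\to\tilde{\mathcal E}$ such that $SP=\tilde PS$.
\end{definition}

Similar operators are conjugate. Indeed, by elliptic regularity the domain of $P^k$ is $H^{mk}$, and a similarity maps it isomorphically onto the domain of $\tilde P^k$. A conjugacy is more general, as it may lose derivatives.

Set $p_1=\re p$, $p_2=\im p$ and, for $I=(i_1,\dots,i_k)\in\{1,2\}^k$ with $|I|=k\geq1$,
$$p_I=H_{p_{i_1}}\cdots H_{p_{i_{k-1}}}p_{i_k}.$$
These real functions are homogeneous of degree $k(m-1)+1$ with respect to $\delta_t$. By the Jacobi identity,
\begin{equation}\label{jacobi}
\{p_I,p_J\}=\sum_{|K|=|I|+|J|}c_{IJ}^K\,p_K,
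\end{equation}
with constants independent of $p$. We define the \emph{complete numerical range} of $p$ as the set of sequences
$$\Sigma_\infty(p)=\big\{\big(p_I(\rho)\big)_I:\ \rho\in X\big\}.$$
Its projection on the first two coordinates is the numerical range $\Sigma(p)=p(X)$.

We finally recall the results of J.~Sj\"ostrand \cite[Section 3]{Sj} on an elliptic quadratic form $q$ with $\Sigma(q)\neq\cc$, a condition which is automatic if $n\geq2$. After multiplication by a constant, $\re q$ is positive definite. The Hamilton map $F_q$ is defined from the polar form of $q$ by $q(v;w)=\sigma(v,F_qw)$. The eigenvalues of $2F_q$ are then $\pm i\lambda_1,\dots,\pm i\lambda_n$ with $\re\lambda_j>0$, and we call the $\lambda_j$ the \emph{frequencies} of $q$. The generalized eigenfunctions of $q^w$ belong to $\mathcal S(\rr^n)$, and its eigenvalues, repeated according to algebraic multiplicity, are
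\begin{equation}\label{spec}
\sum_{j=1}^n\big(k_j+\tfrac12\big)\lambda_j,\qquad k\in\nn^n.
\end{equation}

\subsection{Statement of the main results}

\subsubsection{Case of an arbitrary elliptic operator}

\begin{theorem}\label{A}
If $P$ and $\tilde P$ are conjugate, in particular if they are similar, then
$$n=\tilde n,\qquad\Vol\{|p|\leq1\}=\Vol\{|\tilde p|\leq1\},\qquad\Sigma_\infty(p)=\Sigma_\infty(\tilde p).$$
\end{theorem}

The quantities appearing in \cite{PS}, namely the numerical range, the vanishing of the first bracket and the orders on the boundary rays, are all read off $\Sigma_\infty(p)$. The proof makes no use of the eigenvalues, and applies equally when the spectrum is empty or is the whole plane.

\subsubsection{Case of a symbol satisfying H\"ormander's condition}

We consider two conditions.
\begin{itemize}
\item[(H)] (at a point $\rho$) The differentials $dp_I(\rho)$ span $T^*_\rho X$. This is H\"ormander's bracket condition for the vector fields $H_{\re p}$ and $H_{\im p}$.
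\item[(S)] The functions $p_I$ separate the points of $X_0$.
\end{itemize}

\begin{theorem}\label{B}
Let $P$ and $\tilde P$ be conjugate.

\emph{(i)} If $p$ satisfies \emph{(S)}, and \emph{(H)} at every point of $X_0$, there is a homogeneous symplectic diffeomorphism $\kappa:\tilde X_0\to X_0$ such that $\tilde p=p\circ\kappa$.

\emph{(ii)} Assume that the two manifolds and the two principal symbols are real analytic. If $p$ satisfies \emph{(H)} at $\rho\in X_0$, there is a symplectic diffeomorphism $\kappa$ from an open subset of $\tilde X_0$ onto a neighbourhood of $\rho$ such that $\tilde p=p\circ\kappa$. If \emph{(H)} holds at every point of $X_0$, then $X_0$ and $\tilde X_0$ have a common finite symplectic covering on which the lifts of $p$ and $\tilde p$ coincide. If moreover $X_0$ is simply connected, the conclusion of \emph{(i)} holds.
\end{theorem}

The space $X_0$ is simply connected in the Euclidean setting when $n\geq2$, and in the compact setting when $M$ is simply connected and $n\geq3$. By the Frobenius theorem, an analytic symbol satisfies (H) on a dense open set unless it Poisson commutes, on some open set, with a real function without critical points. The local statement in (ii) therefore applies to every analytic symbol with no such conserved quantity.

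\medskip
\noindent
\textit{Remark.} The covering cannot be omitted. Following T.~Sunada \cite{Su}, take a connected finite Galois covering of a closed analytic manifold $N$, and its quotients $M$, $\tilde M$ by two non-conjugate subgroups having equivalent permutation representations. The lifts to $M$ and $\tilde M$ of any elliptic operator on $N$ are unitarily equivalent. Choose its symbol analytic and satisfying (H) and (S). This is possible, because these conditions are generic (Section \ref{sgen}) and together they are open, as they mean that finitely many brackets embed the shell $1\leq|p|\leq2$. A map $\kappa$ as in (i) would preserve all the brackets. It would thus be an isomorphism of coverings of $T^*N\setminus0$, and the subgroups would be conjugate.

\subsubsection{Case of a generic operator on a closed manifold}

Let $\mathrm{Ell}_m(M)$ be the set of principal symbols of the elliptic differential operators of order $m$ on $M$, with the $C^\infty$ topology on the coefficients. It is a Baire space.

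\begin{theorem}\label{C}
Let $M$ be a closed connected manifold of dimension $n\geq2$. There is a residual subset $\mathcal G$ of $\mathrm{Ell}_m(M)$ with the following property. Let $P$ be any differential operator on $M$ with principal symbol $p\in\mathcal G$, and $\tilde P$ any elliptic differential operator of order $m$ on any closed connected manifold $\tilde M$. If $P$ and $\tilde P$ are conjugate, there is a diffeomorphism $\phi:\tilde M\to M$ such that
$$\tilde p\big(y,{}^t\phi'(y)\xi\big)=p\big(\phi(y),\xi\big),\qquad y\in\tilde M,\ \xi\in T^*_{\phi(y)}M.$$
\end{theorem}

Conversely, the pull-back of $P$ by a diffeomorphism is similar to $P$. The theorem thus describes exactly the principal symbols occurring in the similarity class of $P$. No genericity is required of $\tilde P$ or of the lower order terms. We do not determine which lower order terms occur in the class.

\subsubsection{Case of an elliptic quadratic operator}

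Two quadratic forms are called \emph{symplectically equivalent} if $\tilde q=q\circ\kappa$ for a real linear symplectic isomorphism $\kappa$. We call $q$ \emph{decomposable} if it is symplectically equivalent to a form $q'(x',\xi')+q''(x'',\xi'')$ in two non-empty groups of variables.

\begin{theorem}\label{D}
Let $q$ be an elliptic quadratic form with $\Sigma(q)\neq\cc$.

\emph{(i)} Assume that $q$ is indecomposable, or that all the eigenvalues of $q^w$ are algebraically simple. For an elliptic quadratic form $\tilde q$, the following are equivalent: $q^w$ and $\tilde q^w$ are conjugate; they are similar; they are unitarily equivalent; $q$ and $\tilde q$ are symplectically equivalent.

\emph{(ii)} In all cases, the elliptic quadratic forms $\tilde q$ such that $\tilde q^w$ is conjugate to $q^w$ fall into finitely many classes of symplectic equivalence.
\end{theorem}

The spectrum (\ref{spec}) depends on $2n$ real parameters, whereas the symplectic classes depend on $n(2n+1)$ of them. All these parameters are therefore similarity invariants. The finite ambiguity left in (ii) does occur.

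\begin{proposition}\label{E}
In dimension $n=6$, there are two quadratic forms with positive definite real parts which are not symplectically equivalent, and whose Weyl quantizations are similar.
\end{proposition}

\section{The proofs of the results}

We first list the facts from the semiclassical calculus that we use (see \cite{DiSj} and \cite[Chapters 4 and 14]{Zw}). Let $0<h\leq1$ and $P_h=h^mP$. In the compact setting, $\Op$ is a quantization built from a finite atlas and a partition of unity, with $\Op(1)=1$. In the Euclidean setting, $\Op(a)=(a\circ\delta_h)^w$, so that $P_h=\Op(p)$. For $s\geq0$, we denote by $\|A\|_s$ the norm of an operator $A:L^2\to H^s$.

\medskip
\noindent
\textbf{(Q1)} If $a\in C_0^\infty(X)$, then $\Op(a)$ maps $\mathcal E'$ continuously to $\mathcal E$, and
$$\|\Op(a)\|_s=O(h^{-s}),\quad\|\Op(a)\|_0\leq\sup|a|+o(1),\quad(2\pi h)^n\tr\Op(a)\to\int a.$$

\noindent
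\textbf{(Q2)} There are differential operators $L_k$, $R_k$ on $X$, with $L_0=R_0=p$ and $L_1-R_1=-iH_p$, such that for all $K$ and $s$,
$$P_h\Op(a)=\sum_{k<K}h^k\Op(L_ka),\qquad\Op(a)P_h=\sum_{k<K}h^k\Op(R_ka),$$
up to remainders which are $O(h^{K-s})$ for the norm $\|\cdot\|_s$. Here and in the first estimate of (Q1), the constants are bounded by a $C^l$ norm of $a$ when its support stays in a compact set. The expansions also hold for a symbol $a$ of order $-m$, the remainder being $h^K$ times a semiclassical operator of order $0$. Operators of order at most $0$ have norm $O(h^{-s})$ on $H^s$.

\medskip
\noindent
\textbf{(Q3)} The spectral projection $\Pi_r$ of $P_h^*P_h$ on $[0,r^2]$ has rank $(2\pi h)^{-n}(\Vol\{|p|\leq r\}+o(1))$. If $a\in C_0^\infty(\{|p|<r\})$, then $\|(1-\Pi_r)\Op(a)\|_s=O(h^\infty)$ for all $s$.

\subsection{Invariance of the complete numerical range}

Let $S$ be a conjugacy and $T=S^{-1}$. By continuity, for each $t$ there is $t'$ such that $S$ and $T$ extend to bounded operators from $H^{t'}$ to $H^t$. We fix $s\geq0$ such that both are bounded from $H^s$ to $L^2$. We set $s_1=s+1+\max(n,\tilde n)$, so that the inclusions $H^{s_1}\subset H^s$ are of trace class on both sides.

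\subsubsection{Localization in the values of the symbols}

The next lemma adapts M.~Rosenblum's contour integral \cite{Ro}.

\begin{lemma}\label{loc}
Let $D\subset\cc$ be a closed disc. Let $a\in C_0^\infty(X)$ be such that $p(\operatorname{supp}a)$ lies in the interior of $D$, and let $b\in C_0^\infty(\tilde X)$ be equal to $1$ near $\tilde p^{-1}(D)$. Then, in trace norm,
$$\Op(a)=T\Op(b)S\Op(a)+O(h^\infty).$$
\end{lemma}

\noindent
\textit{Proof of Lemma \ref{loc}.} Set $a_0=(p-z)^{-1}a$, $b_0=(\tilde p-z)^{-1}(1-b)$ and, for $k\geq1$,
$$a_k=-(p-z)^{-1}\sum_{j=1}^kL_ja_{k-j},\qquad b_k=-(\tilde p-z)^{-1}\sum_{j=1}^k\tilde R_jb_{k-j}.$$
Let $A(z)=\sum_{k<K}h^k\Op(a_k)$ and $B(z)=\sum_{k<K}h^k\Op(b_k)$ for $z\in\partial D$. The $b_k$ are symbols of order $-m$, holomorphic in $z$ near $D$. For $k\geq1$, $a_k$ is a finite sum of terms $c\,(p-z)^{-j}$ with $j\geq2$, where $c$ is independent of $z$ and supported in $\operatorname{supp}a$. Hence
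\begin{equation}\label{cont}
\int_{\partial D}A(z)\,dz=-2\pi i\Op(a),\qquad\int_{\partial D}B(z)\,dz=0.
\end{equation}
By (Q2), $(P_h-z)A(z)-\Op(a)$ and $B(z)(\tilde P_h-z)-(1-\Op(b))$ are remainders of order $h^K$. We insert this in the identity
$$B(z)\,S\,(P_h-z)A(z)=B(z)(\tilde P_h-z)\,S\,A(z).$$
If $S$ is bounded from $H^{s_2}$ to $H^{s_1}$, we obtain, uniformly on $\partial D$,
$$\big\|B(z)S\Op(a)-(1-\Op(b))SA(z)\big\|_{s_1}=O(h^{K-s_1-s_2}).$$
Since $K$ is arbitrary, (\ref{cont}) gives $\|(1-\Op(b))S\Op(a)\|_{s_1}=O(h^\infty)$. It remains to apply $T$, which is of trace class from $H^{s_1}$ to $L^2$. $\Box$

\subsubsection{A distribution on the product of the phase spaces}

Let $Y=X\times\tilde X$. We say that a family of distributions $u_h$ is $O(h^\nu)$ in an open set $U\subset Y$ if, for each compact subset of $U$, there are $C$ and $k$ independent of $h$ such that $|u_h(\chi)|\leq Ch^\nu\|\chi\|_{C^k}$ for all smooth $\chi$ supported in that subset. This property is local, and is preserved by differential operators with smooth coefficients.

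For operators $A$ on $L^2(M)$ and $B$ on $L^2(\tilde M)$, we have
\begin{equation}\label{trb}
|\tr(TBSA)|\leq C\,\|B\|_{s}\,\|A\|_{s_1}.
\end{equation}
By (Q1) and the Schwartz kernel theorem, the formula
$$\mu_h(a\otimes b)=\tr\big(T\Op(b)S\Op(a)\big)$$
thus defines a family of distributions which is $O(h^{-N})$ in $Y$, where $N=s+s_1$. We introduce on $Y$ the functions, the complex vector field and the closed set
$$f_I(\rho,\tilde\rho)=p_I(\rho)-\tilde p_I(\tilde\rho),\qquad\mathcal W=H_p+H_{\tilde p},\qquad Z=\{f_I=0\text{ for all }I\},$$
as well as $\ell=p(\rho)-\tilde p(\tilde\rho)$. By the definition of the brackets,
\begin{equation}\label{rec}
\ell=f_1+if_2,\qquad\mathcal Wf_I=f_{(1,I)}+if_{(2,I)}.
\end{equation}

\begin{lemma}\label{eq}
If $\mu_h=O(h^\nu)$ in an open set $U$, then $\ell\mu_h$ and $\mathcal W\mu_h$ are $O(h^{\nu+1})$ in $U$.
\end{lemma}

\noindent
\textit{Proof of Lemma \ref{eq}.} Let $A=\Op(a)$ and $B=\Op(b)$. The operator $TBSA$ maps $\mathcal E'$ to $\mathcal E$, so its commutator with $P_h$ has trace zero. Together with $SP_h=\tilde P_hS$ and $P_hT=T\tilde P_h$, this gives
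$$\tr\big(TBS\,(P_hA)\big)=\tr\big(T(B\tilde P_h)SA\big),\qquad\tr\big(TBS\,(AP_h)\big)=\tr\big(T(\tilde P_hB)SA\big).$$
We expand by (Q2), and bound the remainders by (\ref{trb}) and the kernel theorem. For every $K$ we get, in $Y$,
$$\sum_{k<K}h^k\,{}^t(L_k-\tilde R_k)\mu_h=O(h^{K-N}),\qquad\sum_{k<K}h^k\,{}^t(R_k-\tilde L_k)\mu_h=O(h^{K-N}).$$
Take $K\geq\max(2,\nu+N+2)$. In both sums the term $k=0$ is $\ell\mu_h$, which is therefore $O(h^{\nu+1})$ in $U$. In the difference of the two sums this term cancels, and the term $k=1$ is $-ih\,{}^t\mathcal W\mu_h$. It is therefore $O(h^{\nu+2})$ in $U$. Finally ${}^t\mathcal W=-\mathcal W$, because Hamilton vector fields are divergence free. $\Box$

\begin{proposition}\label{key}
For every $\nu$, we have $\mu_h=O(h^\nu)$ in $Y\setminus Z$.
\end{proposition}

\noindent
\textit{Proof of Proposition \ref{key}.} The estimate holds for $\nu=-N$. Assume it for some $\nu$, and fix $y\in Y\setminus Z$. In the ring of germs at $y$ of smooth complex functions, consider the ideal
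$$\mathcal J=\{f:\ f\mu_h=O(h^{\nu+1})\text{ near }y\}$$
and its radical $\sqrt{\mathcal J}$. It suffices to prove that $1\in\mathcal J$.

\medskip
\noindent
\textbf{Step 1.} \emph{The radical is stable under $\mathcal W$.} The identity $(\mathcal Wf)\mu_h=\mathcal W(f\mu_h)-f\mathcal W\mu_h$ and Lemma \ref{eq} show that $\mathcal W\mathcal J\subset\mathcal J$. The passage to the radical is a classical fact of differential algebra \cite{Ka}. Suppose that $f^j\in\mathcal J$, and set $g_l=f^{j-l}(\mathcal Wf)^{2l-1}$ for $1\leq l\leq j$. Then $jg_1=\mathcal W(f^j)$ and, for $l<j$,
$$(j-l)\,g_{l+1}=(\mathcal Wf)(\mathcal Wg_l)-(2l-1)\,g_l\,\mathcal W^2f.$$
By induction, $g_j=(\mathcal Wf)^{2j-1}$ belongs to $\mathcal J$.

\medskip
\noindent
\textbf{Step 2.} \emph{The radical is stable under complex conjugation.} Let $f\in\mathcal J$. For smooth $\chi$ supported in a fixed small neighbourhood of $y$, we have
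\begin{equation}\label{ck}
|\mu_h(f\chi)|\leq Ch^{\nu+1}\|\chi\|_{C^k}.
\end{equation}
After increasing $k$, all the $\mu_h$ have order at most $k$ in this neighbourhood. By regularization, (\ref{ck}) then holds for $\chi$ of class $C^k$. The function $G(w)=\overline w^{\,k+2}/w$, with $G(0)=0$, is smooth away from $0$ and homogeneous of degree $k+1$, so it is of class $C^k$ on $\cc$. Applying (\ref{ck}) to $G(f)\chi$, we find $\overline f^{\,k+2}\in\mathcal J$. The claim follows by taking for $f$ a power of an element of $\sqrt{\mathcal J}$.

\medskip
By Lemma \ref{eq}, $\ell\in\mathcal J$. The $f_I$ being real, (\ref{rec}) and the two steps show by induction on $|I|$ that all of them belong to $\sqrt{\mathcal J}$. Since $y\notin Z$, one of them is invertible at $y$. Hence $1\in\mathcal J$. $\Box$

\subsubsection{End of the proof}

\noindent
\textit{Proof of Theorem \ref{A}.} Let $\rho\in X$, and suppose that $\{\rho\}\times\tilde X$ does not meet $Z$. Take a disc $D$ centred at $p(\rho)$, and $b$ as in Lemma \ref{loc}. Since $Z$ is closed and $\operatorname{supp}b$ is compact, there is a non-zero $a\geq0$, supported near $\rho$, such that Lemma \ref{loc} applies and $\operatorname{supp}(a\otimes b)$ does not meet $Z$. By Proposition \ref{key},
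$$\tr\Op(a)=\mu_h(a\otimes b)+O(h^\infty)=O(h^\infty),$$
which contradicts (Q1). Thus $\Sigma_\infty(p)\subset\Sigma_\infty(\tilde p)$, and equality holds by symmetry.

Now let $D$ be the unit disc and $r>1$. Take $a$ and $b$ as in Lemma \ref{loc}, with $0\leq a\leq1$ and $b$ supported in $\{|\tilde p|<r\}$. By that lemma and (Q3), the operator $F=T\tilde\Pi_r\Op(b)S\Op(a)$ differs from $\Op(a)$ by $O(h^\infty)$ in trace norm. In particular $\|F\|_0\leq1+o(1)$. The inequality $|\tr F|\leq\|F\|_0\operatorname{rank}F$ gives
$$(2\pi h)^{-n}\Big(\int a+o(1)\Big)\leq(2\pi h)^{-\tilde n}\big(\Vol\{|\tilde p|\leq r\}+o(1)\big).$$
Hence $n\leq\tilde n$, and $n=\tilde n$ by symmetry. Taking the supremum over $a$ and letting $r\to1$, we get $\Vol\{|p|\leq1\}\leq\Vol\{|\tilde p|\leq1\}$. Equality again holds by symmetry. $\Box$

\subsection{Construction of the symplectic transformation}

Theorem \ref{A} says that $Z$ projects onto $X$ and onto $\tilde X$. The set $Z$ is invariant under simultaneous dilations, and $p=\tilde p$ on it. So the two projections of $Z_0=Z\cap(X_0\times\tilde X_0)$ to $X_0$ and $\tilde X_0$ are surjective and proper. What follows is modelled on the uniqueness of minimal realizations in control theory, due to H.J.~Sussmann \cite{Sus}; see \cite{vdS,CI} for Hamiltonian systems.

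\begin{lemma}\label{graph}
Let $(\rho,\tilde\rho)\in Z$, and assume that $p$ satisfies \emph{(H)} at $\rho$. Near $(\rho,\tilde\rho)$, the set $Z$ is contained in the graph of a local diffeomorphism $\kappa$ sending $\tilde\rho$ to $\rho$. The differential of $\kappa$ is symplectic at every point of this graph which belongs to $Z$.
\end{lemma}

\noindent
\textit{Proof of Lemma \ref{graph}.} Choose indices such that $\Phi=(p_{I_1},\dots,p_{I_{2n}})$ is a system of coordinates at $\rho$, and define $\tilde\Phi$ with the same indices. By (\ref{jacobi}), the matrices $(\{p_{I_j},p_{I_k}\})$ and $(\{\tilde p_{I_j},\tilde p_{I_k}\})$ agree on $Z$. The first one is invertible at $\rho$, so the second one is invertible at $\tilde\rho$. The differentials $d\tilde p_{I_j}(\tilde\rho)$ are therefore independent. As $n=\tilde n$, $\tilde\Phi$ is a system of coordinates at $\tilde\rho$, and we set $\kappa=\Phi^{-1}\circ\tilde\Phi$. The two matrices represent the Poisson tensors in these coordinates, which gives the last assertion. $\Box$

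\medskip
\noindent
\textit{Proof of Theorem \ref{B}.} (i) By (S), $Z_0$ is the graph of a surjective homogeneous map $\kappa:\tilde X_0\to X_0$ with $\tilde p=p\circ\kappa$. It is continuous because $Z$ is closed and $p$ is proper. By Lemma \ref{graph}, it is a local symplectic diffeomorphism. If a point had two preimages, the same would hold on an open cone. We would then have $\Vol\{|\tilde p|\leq1\}>\Vol\{|p|\leq1\}$, contradicting Theorem \ref{A}.

(ii) By (\ref{rec}), the $f_I$ vanish to infinite order along any integral curve of $\re\mathcal W$ or $\im\mathcal W$ issued from a point of $Z$. By analyticity, $Z$ is invariant under the local flows of these two fields. Let $(\rho,\tilde\rho)\in Z_0$, with (H) at $\rho$. By the Chow--Rashevskii theorem, for every $\eps>0$, the points reached from $\rho$ along the flows of $\pm H_{p_1}$ and $\pm H_{p_2}$ in total time less than $\eps$ fill a neighbourhood of $\rho$. For small $\eps$, these paths lift to paths in $Z$ staying close to $(\rho,\tilde\rho)$. Hence $Z$ coincides near this point with the graph given by Lemma \ref{graph}. This proves the local statement.

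If (H) holds on $X_0$, then $Z_0$ is a manifold. Its two projections are proper surjective local diffeomorphisms, hence finite coverings, and they pull back the symplectic forms and the symbols to the same objects. If $X_0$ is simply connected, a connected component of $Z_0$ is the graph of a homogeneous symplectic covering $X_0\to\tilde X_0$. This covering is injective by the volume argument used in (i). $\Box$

\subsection{The generic case}\label{sgen}

We are in the compact setting. Let $\pi:X\to M$ be the projection, and let $\Omega_p\subset X_0$ be the open set where the vectors $\partial_\xi p_1$ and $\partial_\xi p_2$ are linearly independent. Set $d=(2n+1)m$. For $|I|\leq2n+1$, the bracket $p_I$ is a polynomial in $\xi$ of degree at most $d$. We add a third condition, which characterizes the fibres.
\begin{itemize}
\item[(F)] The set $\Omega_p$ is dense. If $\gamma$ is a germ of smooth curve in $\Omega_p$ such that $p_I\circ\gamma$ is a polynomial of degree at most $d$ for all $|I|\leq2n+1$, then $(\pi\circ\gamma)'(0)=0$.
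\end{itemize}

\begin{proposition}\label{gen}
The set $\mathcal G$ of symbols satisfying \emph{(S)}, \emph{(F)}, and \emph{(H)} at every point of $X_0$, is residual in $\mathrm{Ell}_m(M)$.
\end{proposition}

The proof is a transversality argument in the spirit of F.~Takens' embedding theorem \cite{Ta}. We use it in the following form.

\begin{lemma}\label{trans}
Let $\mathcal N$ be a manifold of finite dimension and $\mathcal O$ an open subset of $\mathrm{Ell}_m(M)\times\mathcal N$. Let $F_j(p,y)$ be real functions on $\mathcal O$. Assume that they are smooth when $p$ is restricted to any finite dimensional affine subspace, and that they and their directional derivatives in $p$ are continuous on $\mathcal O$. Suppose that at each common zero of the $F_j$, their differentials in $p$ span a space of dimension greater than $\dim\mathcal N$. Then the set of $p$ for which the $F_j(p,\cdot)$ have a common zero is meagre.
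\end{lemma}

\noindent
\textit{Proof of Lemma \ref{trans}.} Let $r=\dim\mathcal N+1$. At a common zero, choose $r$ of the functions, forming a map $F$, and a real $r$-dimensional space $E$ of symbols on which $d_pF$ is invertible. This remains true near $\mathcal V\times C$, where $\mathcal V$ is an open neighbourhood of the symbol and $C$ a compact neighbourhood of the point. The set of $p\in\mathcal V$ such that $F(p,\cdot)$ vanishes somewhere on $C$ is closed in $\mathcal V$. Its intersection with any translate of $E$ lies in a smooth image of a manifold of dimension $r-1$, so it has measure zero. This set is therefore nowhere dense. By separability, countably many sets $\mathcal V\times C$ cover all the common zeros. $\Box$

\medskip
\noindent
\textit{Proof of Proposition \ref{gen}.} For $\theta\in\rr$, let $a=\re(e^{-i\theta}p)$. The function $H_a^k\im(e^{-i\theta}p)$ is a linear combination of the $p_I$ with $|I|=k+1$, with coefficients depending only on $\theta$. Replacing $p$ by $p+ie^{i\theta}b$, where $b$ is a real symbol, leaves $a$ unchanged and adds $H_a^kb$ to this function. We only use variations of this kind. Below, $r$ denotes a real symbol, homogeneous polynomial of degree $m$ in $\xi$, and $\psi$ a real smooth function on $M$.

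\medskip
\noindent
\textbf{Condition (S).} Let $\mathcal N$ be the set of pairs of distinct points $\rho=(x,\xi)$, $\rho'=(x',\xi')$ of $X_0$, and $F_I=p_I(\rho)-p_I(\rho')$. At a common zero, take $\theta=\arg p(\rho)$. Then $a(\rho)=a(\rho')>0$, and $\partial_\xi a(\rho)\neq0$ by Euler's identity. It is enough to show that, as $b$ varies, the functions
\begin{equation}\label{fs}
t\mapsto b(e^{tH_a}\rho)-b(e^{tH_a}\rho')
\end{equation}
have infinitely many different finite orders of vanishing at $0$. Their derivatives at $0$, as linear forms in $b$, then span a space of infinite dimension.

Take $b=\psi^kr$, with $\psi(x)=0$, $d\psi(\partial_\xi a(\rho))\neq0$ and $r(\rho)\neq0$. If $x'\neq x$, choose $r$ vanishing near the fibre of $x'$. If $x'=x$ and $\xi'$ is not collinear with $\xi$, choose $r$ with $r(\rho')=0$. In both cases (\ref{fs}) has order exactly $k$. In the remaining case, $a(\rho)=a(\rho')$ forces $\xi'=-\xi$ and $m$ even. Then $r(\rho')=r(\rho)$ and $\partial_\xi a(\rho')=-\partial_\xi a(\rho)$, so (\ref{fs}) has order exactly $k$ for every odd $k$.

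\medskip
\noindent
\textbf{Condition (H).} Let $\mathcal N$ be the set of non-zero tangent vectors $v=(v_x,v_\xi)$ at points $\rho=(x,\xi)\in X_0$, and $F_I=dp_I(v)$. At a common zero, take $\theta=\arg p(\rho)$, and let $v(t)$ be the image of $v$ under the flow of $H_a$. Then $d(H_a^jb)(v)$ is the $j$-th derivative at $0$ of the function $t\mapsto db(v(t))$. For $b=\psi^kr$, with $\psi$ as above, this function is
$$k\psi^{k-1}r\,d\psi(v(t))+\psi^k\,dr(v(t)).$$
If $v_x\neq0$, we require in addition $d\psi(v_x)\neq0$ and $r(\rho)\neq0$. The order is then exactly $k-1$. If $v_x=0$, then $v_\xi$ is not collinear with $\xi$, since $da(v)=0$ and $a(\rho)\neq0$. We choose $r$ with $r(\rho)=0$ and $dr(v)\neq0$. The first term is $O(t^{k+1})$, and the order is exactly $k$. The rank is again infinite.

\medskip
\noindent
\textbf{Condition (F).} Since $n\geq2$, the condition $\rho\in\Omega_p$ is open and dense in $p$ for each fixed $\rho\in X_0$. Using a countable dense set of points, we see that $\Omega_p$ is dense for $p$ in a residual set.

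Fix $K$ such that $(2n+1)(K-d)>2n(K+1)$. Let $\mathcal N$ be the manifold of $K$-jets at $0$ of curves $\gamma$ in $X_0$ with $(\pi\circ\gamma)'(0)\neq0$. It has dimension $2n(K+1)$. Let $\mathcal O$ be defined by $\gamma(0)\in\Omega_p$, and consider the functions
$$(p_I\circ\gamma)^{(j)}(0),\qquad|I|\leq2n+1,\quad d<j\leq K.$$
At a point of $\mathcal O$, we can choose $\theta$ such that $\partial_\xi a(\gamma(0))$ and $(\pi\circ\gamma)'(0)$ are independent. Then $(u,t)\mapsto\pi(e^{tH_a}\gamma(u))$ is an immersion at $0$. Take $b=\psi r$ with $r(\gamma(0))\neq0$. By a suitable choice of $\psi$, we can prescribe any finite jet of $b(e^{tH_a}\gamma(u))$ at $0$. The linear forms $b\mapsto(H_a^kb\circ\gamma)^{(j)}(0)$, for $0\leq k\leq2n$ and $d<j\leq K$, are therefore independent. Their number exceeds $\dim\mathcal N$.

\medskip
In the three cases, Lemma \ref{trans} shows that the exceptional set is meagre. $\Box$

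\medskip
\noindent
\textit{Proof of Theorem \ref{C}.} Let $p\in\mathcal G$, and let $\kappa$ be given by Theorem \ref{B}(i). Then $p_I\circ\kappa=\tilde p_I$ for all $I$. If $\kappa(y,\eta)\in\Omega_p$, condition (F) applies to each curve $u\mapsto\kappa(y,\eta+u\eta')$, because the $\tilde p_I$ are polynomial on the fibres. So $\partial_\eta(\pi\circ\kappa)=0$ on a dense set, and thus everywhere. The fibres of $\tilde X_0$ are connected, so that
$$\kappa(y,\eta)=\big(\phi(y),\xi(y,\eta)\big)$$
with $\phi$ smooth. A homogeneous symplectic map preserves the Liouville form, which means that ${}^t\phi'(y)\xi(y,\eta)=\eta$. Hence $\phi'(y)$ is invertible and $\kappa$ is the cotangent lift of $\phi$. As $\kappa$ is bijective, $\phi$ is a diffeomorphism. $\Box$

\subsection{The quadratic case}

Let $q^w$ and $\tilde q^w$ be conjugate, with $\Sigma(q)\neq\cc$. By Theorem \ref{A}, $n=\tilde n$ and $\Sigma(q)=\Sigma(\tilde q)$. Multiplying both forms by the same constant, we may assume that their real parts are positive definite.

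The two operators have the same eigenvalues, with the same algebraic multiplicities. It follows that \emph{$q$ and $\tilde q$ have the same frequencies}. Indeed, subtracting from (\ref{spec}) the eigenvalue of least real part gives the family of sums $\sum k_j\lambda_j$. If some frequencies have been found, remove from this family the sums involving only those. Any remaining element of least real part is then a further frequency.

\subsubsection{Two representations of one Lie algebra}

By Theorem \ref{A}, a finite real combination $f=\sum c_Iq_I$ has the same range as $\tilde f=\sum c_I\tilde q_I$. With (\ref{jacobi}), this shows that $f\mapsto\tilde f$ is a well-defined isomorphism from the Lie algebra $\g$ generated by $a=\re q$ and $b=\im q$ onto the one generated by $\re\tilde q$ and $\im\tilde q$. Moreover,
\begin{equation}\label{pos}
f\geq0\iff\tilde f\geq0.
\end{equation}
The formulas $f\cdot v=-2F_fv$ and $f\cdot v=-2F_{\tilde f}v$ define two faithful representations of $\g$ on $\rr^{2n}$. We call them $V$ and $\tilde V$. They preserve $\sigma$, and in $V$ we have
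\begin{equation}\label{act}
\sigma(f\cdot v,w)=2f(v;w).
\end{equation}
The same holds in $\tilde V$ with $\tilde f$ on the right, and everything said below about $V$ applies to $\tilde V$. Such modules are studied by K.-H.~Neeb \cite{Ne}. We only need the standard theory of weights \cite{Kn}.

\begin{lemma}\label{moser}
If $V$ and $\tilde V$ are isomorphic $\g$-modules, then $q$ and $\tilde q$ are symplectically equivalent.
\end{lemma}

\noindent
\textit{Proof of Lemma \ref{moser}.} We use Moser's method. Identifying the two modules, we get two invariant symplectic forms $\sigma_0$, $\sigma_1$ on $V$, with $\sigma_j(a\cdot v,v)>0$ for $v\neq0$. The forms $\sigma_t=(1-t)\sigma_0+t\sigma_1$ have the same property, so they are non-degenerate. Define $C_t$ by $2\sigma_t(C_tv,w)=(\sigma_0-\sigma_1)(v,w)$. It commutes with $\g$. The solution of $\chi_t'=C_t\chi_t$, $\chi_0=1$, also commutes with $\g$, and $\chi_t^*\sigma_t$ is constant. There is therefore a symplectic isomorphism of modules $\kappa:\tilde V\to V$, and (\ref{act}) gives $\tilde q=q\circ\kappa$. $\Box$

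\medskip
Since $\sigma(a\cdot v,v)>0$, every invariant subspace of $V$ is symplectic, and its symplectic orthogonal is an invariant complement. So $V$ is completely reducible. By (\ref{act}), it is irreducible if $q$ is indecomposable. Having a faithful completely reducible representation, $\g$ is the direct sum of its centre and of the semisimple algebra $\fs=[\g,\g]$.

The elements of $\g$ commuting with $a$ act by skew-symmetric maps for the Euclidean structure defined by $a$. In particular $a$ lies in a Cartan subalgebra $\ft$, and $V_\cc$ is the sum of the weight spaces
$$\{v:\ f\cdot v=i\beta(f)v\text{ for all }f\in\ft\},$$
where the weights $\beta$ are \emph{real} linear forms on $\ft$. We normalize the roots $\alpha$ in the same way. By faithfulness, each root is a difference of two weights. The coroots $\alpha^\vee$ span $\ft\cap\fs$. The set of weights is invariant under $\beta\mapsto-\beta$ and under the Weyl group $W$, which is generated by the reflections $s_\alpha\beta=\beta-\beta(\alpha^\vee)\alpha$. The weights and their multiplicities determine $V_\cc$, and hence $V$, up to isomorphism.

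Consider the Hermitian form $\langle v,w\rangle=i\sigma(v,\overline w)$ on $V_\cc$. It satisfies $\langle e\cdot v,w\rangle=-\langle v,\overline e\cdot w\rangle$ for $e\in\g_\cc$. If $t\in\rr$ and $(a+itb)\cdot v=i\lambda v$ with $v\neq0$, then (\ref{act}) gives
\begin{equation}\label{sign}
(\re\lambda)\,\langle v,v\rangle=2a(v;\overline v)>0.
\end{equation}
Taking $t=0$, we see that $\beta(a)\neq0$ for every weight, and that $\langle\cdot,\cdot\rangle$ is definite on its weight space, with the sign of $\beta(a)$. We call $\beta$ \emph{positive} if $\beta(a)>0$. Let $\beta_1,\dots,\beta_n$ and $\tilde\beta_1,\dots,\tilde\beta_n$ be the positive weights of $V$ and $\tilde V$, with multiplicity. The weight spaces are mutually orthogonal, so by (\ref{act}) an element $f\in\ft$ is non-negative if and only if $\beta_j(f)\geq0$ for all $j$. By (\ref{pos}) and duality,
\begin{equation}\label{cone}
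\sum_j\rr_+\beta_j=\sum_j\rr_+\tilde\beta_j.
\end{equation}

\begin{lemma}\label{zeta}
There is $\zeta\in\ft_\cc$, conjugate to the semisimple part of $q=a+ib\in\g_\cc$, such that after reordering $\beta_j(\zeta)=\tilde\beta_j(\zeta)=\lambda_j$ for all $j$. A real linear form on $\ft$ is determined by its value at $\zeta$ and its restriction to $\ft\cap\fs$.
\end{lemma}

\noindent
\textit{Proof of Lemma \ref{zeta}.} The semisimple part of $a+itb$ is conjugate under the adjoint group to some $\zeta_t\in\ft_\cc$. By Chevalley's restriction theorem, the class of $\zeta_t$ in $\ft_\cc/W$ is continuous in $t$. The eigenvalues of $a+itb$ in either module are the numbers $i\beta(\zeta_t)$, where $\beta$ runs through its weights. By (\ref{sign}), $\zeta_t$ lies in the $W$-invariant open set where $\re\beta\neq0$ for all weights of both modules. The group $W$ permutes the components of this set, so $\zeta=\zeta_1$ may be chosen in the component of $\zeta_0=a$. Then the $\beta_j(\zeta)$ and the $\tilde\beta_j(\zeta)$ have positive real parts. They are thus the frequencies of $q$ and of $\tilde q$, which coincide.

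Suppose that a real form vanishes on $\ft\cap\fs$ and at $\zeta$. Extend it to $\g$ by $0$ on $\fs$. Since $q-\zeta\in\fs_\cc$, it vanishes at $a+ib$. Being real, it vanishes at $a$ and at $b$. These two elements span $\g/\fs$, so the form is zero. $\Box$

\medskip
Recall that a weight of an irreducible module is \emph{extremal} if it lies in the $W$-orbit of the highest weight.

\begin{lemma}\label{string}
Let $\beta$ be a positive weight which occurs, and is not extremal, in an irreducible component of $V_\cc$. Then there is a root $\alpha$, not collinear with $\beta$, such that $\beta+\alpha$ and $\beta-\alpha$ are positive weights.
\end{lemma}

\noindent
\textit{Proof of Lemma \ref{string}.} Order the roots so that $\beta$ is dominant. As $\beta$ is not the highest weight, there is a root $\alpha$ with $\beta(\alpha^\vee)\geq0$ such that $\beta+\alpha$ is a weight of the component. Let $\beta'=\beta+r\alpha$ be such a weight with $r\geq1$ maximal, and $N=\beta'(\alpha^\vee)\geq2r$. Let $v\neq0$ have weight $\beta'$ in the component, and let $e$ be a root vector for $\alpha$. Then $\overline e$ is a root vector for $-\alpha$.

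By the representation theory of $\mathfrak{sl}_2$, the vectors $v_l=\overline e^{\,l}\cdot v$ are non-zero for $0\leq l\leq N$, and $e\cdot v_{l+1}=c(l+1)(N-l)v_l$ with $c$ independent of $l$. Hence
$$\langle v_{l+1},v_{l+1}\rangle=-c(l+1)(N-l)\langle v_l,v_l\rangle.$$
The signs of the non-zero real numbers $\langle v_l,v_l\rangle$ are therefore constant or alternating. They are also the signs of $(\beta'-l\alpha)(a)$, which is monotone in $l$. As there are at least three of them, they are constant. The weights $\beta'-l\alpha$ include $\beta$, $\beta\pm\alpha$ and $s_\alpha\beta$, which are thus all positive. In particular $s_\alpha\beta\neq-\beta$, so $\alpha$ is not collinear with $\beta$. $\Box$

\subsubsection{The classification}

\noindent
\textit{Proof of Theorem \ref{D}.} We begin with (ii). The form $q$ being fixed, so are $\g$ and $\ft$, and $\zeta$ belongs to a fixed finite set. The semisimple algebra $\fs_\cc$ has finitely many representations of dimension $2n$. So there are finitely many possibilities for the restrictions of the $\tilde\beta_j$ to $\ft\cap\fs$. By Lemma \ref{zeta}, the same is true of the $\tilde\beta_j$ themselves, and hence of the module $\tilde V$. By Lemma \ref{moser}, two forms $\tilde q$ giving isomorphic modules are symplectically equivalent.

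In (i), symplectic equivalence implies unitary equivalence by the metaplectic invariance of the Weyl quantization \cite[Theorem 18.5.9]{Ho}. By Lemma \ref{moser}, it only remains to show that $V\simeq\tilde V$ when the operators are conjugate.

\medskip
\noindent
\textbf{Case 1.} \emph{The eigenvalues are simple.} By (\ref{spec}), the $\lambda_j$ are linearly independent over $\zz$. Evaluation at $\zeta$ is then injective on the group generated by the $\beta_j$, and this group contains the roots. For a root $\alpha$ and $r\in\zz$, it follows that $\beta_j+r\alpha$ is a weight of $V$ if and only if
$$\lambda_j+r\alpha(\zeta)\in\{\pm\lambda_1,\dots,\pm\lambda_n\}.$$
By invariance under $s_\alpha$, the finite non-empty set of such $r$ is symmetric about $-\beta_j(\alpha^\vee)/2$. The same reasoning in $\tilde V$ shows that it is symmetric about $-\tilde\beta_j(\alpha^\vee)/2$. So $\beta_j$ and $\tilde\beta_j$ agree on all the coroots, and they are equal by Lemma \ref{zeta}.

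\medskip
\noindent
\textbf{Case 2.} \emph{The form $q$ is indecomposable.} The cone (\ref{cone}) contains no line, so it has an extreme ray. This ray contains a positive weight $\beta$ of $V$ and a positive weight $c\beta$ of $\tilde V$, with $c>0$. By Lemma \ref{string}, each of them is extremal in every irreducible component where it occurs.

Since $V$ is irreducible, $V_\cc$ is irreducible or is the sum of two complex conjugate irreducible modules. The extremal weights of its components thus form the set $W\beta\cup(-W\beta)$. Multiplication by $c$ maps this set into the set of weights of $\tilde V$.

Let $\lambda_-$ and $\lambda_+$ be the least and the greatest of the positive numbers $\re\beta_j(\zeta)$. They are attained at vertices of the convex hull of the $\beta_j$, and these vertices are extremal weights by Lemma \ref{string}. Hence $c\lambda_-$ and $c\lambda_+$ occur among the numbers $\re\tilde\beta_j(\zeta)$. By Lemma \ref{zeta}, these numbers lie in $[\lambda_-,\lambda_+]$, which forces $c=1$.

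The modules $V_\cc$ and $\tilde V_\cc$ now have irreducible components with a common extremal weight, and such components are isomorphic. So there is a non-zero homomorphism $V\to\tilde V$. It is bijective, since $V$ is irreducible and the dimensions agree. $\Box$

\subsubsection{A similarity which is not metaplectic}

\noindent
\textit{Proof of Proposition \ref{E}.} For a complex $n\times n$ matrix $A$, let
$$q_A=\sum_{j,k}A_{jk}\overline z_jz_k,\qquad z=(x+i\xi)/\sqrt2,$$
and let $\pi_k(A)$ be the derivation induced by $A$ on the symmetric power $S^k\cc^n$. We write $\simeq$ for unitary equivalence. In the Hermite basis,
\begin{equation}\label{fock}
q_A^w-\tfrac12\tr A\simeq\bigoplus_{k\geq0}\pi_k(A),\qquad\text{and}\qquad\{\re q_A,\im q_A\}=-\tfrac12\,q_{[A,A^*]}.
\end{equation}
Consider the matrices
$$B=\eps\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad C=\eps\begin{pmatrix}1&1\\0&-1\end{pmatrix}=GBG^{-1},$$
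where $G$ is a fixed invertible matrix. On $\cc^2\oplus S^2\cc^2\oplus\cc=\cc^6$, set
$$A=(1+B)\oplus(2+\pi_2(C))\oplus2,\qquad\tilde A=(1+C)\oplus(2+\pi_2(B))\oplus2.$$
For small $\eps>0$, the forms $q_A$ and $q_{\tilde A}$ have positive definite real parts, and $\tr A=\tr\tilde A=10$. Let $\pm\delta\neq0$ be the eigenvalues of $[C,C^*]$. The non-zero eigenvalues of $[A,A^*]$ are $\pm2\delta$, and those of $[\tilde A,\tilde A^*]$ are $\pm\delta$. By (\ref{fock}), the Hamilton maps of the two Poisson brackets have different spectra. So the two forms are not symplectically equivalent.

Set $Y_{k,l}=\pi_k(B)\otimes1+1\otimes\pi_l(C)$ on $S^k\cc^2\otimes S^l\cc^2$. We use the classical decompositions
$$S^d(S^2\cc^2)=\bigoplus_{0\leq j\leq d/2}S^{2d-4j}\cc^2,\qquad S^k\cc^2\otimes\cc^2=S^{k+1}\cc^2\oplus S^{k-1}\cc^2,$$
with $S^{-1}\cc^2=0$. They are realized by unitary maps commuting with $SU(2)$, hence with $\mathfrak{sl}_2(\cc)$. The first one and (\ref{fock}) give
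$$q_A^w-5\simeq\bigoplus_{\substack{k,l,r,j\geq0\\ l\text{ even}}}(k+l+2r+4j+Y_{k,l}).$$
The same formula holds for $\tilde A$, with the condition that $k$ is even instead of $l$. The blocks with $k$ and $l$ both even are common to the two sums. For odd $N$, put
$$O_N=\bigoplus_{k+l=N,\ l\text{ even}}Y_{k,l},\qquad\tilde O_N=\bigoplus_{k+l=N,\ k\text{ even}}Y_{k,l},$$
both sums being empty for $N=-1$. Let $E_N$ be the sum of the $Y_{k,l}$ with $k$, $l$ even and $k+l=N-1$. The second decomposition gives, for odd $N\geq1$,
$$O_N\oplus O_{N-2}\simeq E_N\otimes1+1\otimes B,\qquad\tilde O_N\oplus\tilde O_{N-2}\simeq E_N\otimes1+1\otimes C.$$
The two right-hand sides are conjugated by $1\otimes G$.

Fix $j$ and an odd value $L$ of $k+l+2r$. The corresponding blocks of $q_A^w-5$ add up to $L+4j+(O_L\oplus O_{L-2}\oplus\dots\oplus O_1)$, and likewise for $\tilde A$. We group the indices in pairs $(L,L-2)$, $(L-4,L-6),\dots$, the last pair being $(3,1)$ or $(1,-1)$. The two operators are then orthogonal sums of finite matrices which are similar term by term, through maps bounded by $\max(1,\|G\|)$ whose inverses are bounded by $\max(1,\|G^{-1}\|)$. The domains are the maximal ones, so the sum of these maps is a similarity between $q_A^w$ and $q_{\tilde A}^w$. $\Box$

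\end{document}
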